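\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[parfill]{parskip}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\foc}{\mathfrak{foc}}
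\newcommand{\hyp}{\mathfrak{hyp}}

\title{On Puig's characterisation of nilpotent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$, and let $B$ be a block of a finite group over $k$. Puig conjectured that $B$ is nilpotent as soon as the block attached to each of its Brauer elements has a single simple module. We prove this at every prime, by bounding part of $\HH^1(B)$ from above; the bound is stated in terms of the non-Schur elements studied in \cite{Ant}. We also show that it is enough to test the Brauer elements of order dividing $p$, or dividing $4$ when $p=2$. Both results use a recent theorem of Zhang and Zhou on blocks with one simple module.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, $k$ an algebraically closed field of characteristic $p>0$, and $B$ a block of $kG$. Write $l(B)$ for the number of simple $B$-modules. Brou\'e and Puig \cite{BP} showed that if $B$ is nilpotent, then $l(e)=1$ for every $B$-Brauer element (or subsection) $(x,e)$. Puig conjectured the converse.

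\begin{conjecture}[{\cite{Pui88}; see also \cite[Conjecture 6.3.3]{Cra}, \cite{Sam20}}]\label{conj}
If $l(e)=1$ for every $B$-Brauer element $(x,e)$, then $B$ is nilpotent.
\end{conjecture}

By Brauer's formula for the number of ordinary characters, the hypothesis says that $B$ has exactly as many irreducible characters as its fusion system has classes of elements. Our main result settles the conjecture.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds for all finite groups and all primes.
\end{theorem}

We also show that only elements of small order need to be tested.

\begin{theorem}\label{small}
Set $q=p$ if $p$ is odd, and $q=4$ if $p=2$. If $l(e)=1$ for every $B$-Brauer element $(x,e)$ with $x^q=1$, then $B$ is nilpotent.
\end{theorem}

The elements of order $4$ cannot be omitted; see Example \ref{ex}.

For principal blocks the condition $l(B)=1$ already forces nilpotency, by a theorem of Brauer, but for other blocks it does not. Puig and Watanabe \cite{PW} proved Conjecture \ref{conj} for abelian defect groups. Watanabe \cite{Wat} studied its relation to Alperin's weight conjecture, for which a proof has now been announced \cite{OAI}; we do not use the weight conjecture. Kessar, Linckelmann and Navarro \cite{KLN} gave a different characterisation of nilpotent blocks, in terms of characters of height zero and the focal subgroup. Sambale \cite[Conjecture 8]{Sam20} has proposed a numerical strengthening of Conjecture \ref{conj}, which we do not address.

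Malle, Navarro and Sp\"ath \cite{MNS} proved that if $l(B)=1$ then the simple module lifts to characteristic zero. Recently Zhang and Zhou \cite{ZZ} showed that such a block is Morita equivalent, in characteristic zero, to a block of a solvable group. Using derivations of basic algebras, they also showed that a block which is Morita equivalent over $k$ to the group algebra of a $p$-group is nilpotent. The first of these results is an essential input here. It is the only preprint on which our proofs depend, and the only place where the classification of finite simple groups enters. We use nothing about the equivalence beyond its existence. An arbitrary Morita equivalence is not known to respect Brauer elements, so we need invariants which can be carried across it.

Our use of derivations is motivated by the work of Antrobus \cite{Ant}, which builds on \cite{FJL} and \cite{ABR}. An element $y\in G$ is \emph{extra non-Schur} if some homomorphism $C_G(y)\to k^+$ does not vanish on $y$. Given a suitable Brauer element $(x,e)$, Antrobus finds a $p'$-element $z\in C_G(x)$ such that $xz$ is extra non-Schur, and detects the resulting derivation of $B$ in the block $e$. In the opposite direction, we read off the derivations of $B$ from its Brauer elements.

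\begin{definition}
A $B$-Brauer element $(x,e)$ is \emph{non-Schur} if $xz$ is extra non-Schur for some $p'$-element $z\in C_G(x)$.
\end{definition}

Write $\HH^1_{p'}(B)$ for the image of $\HH^1(B)$ in those summands of the centralizer decomposition of $\HH^1(kG)$ which are indexed by $p'$-elements. If $B$ has defect group $D$ and fusion system $\F$, write $r(B)$ for the rank of the abelian group $D/\foc(\F)$.

\begin{theorem}\label{upper}
For every block $B$ we have
\[
\dim \HH^1_{p'}(B)\leq r(B)+\sum_{(x,e)}\bigl(l(e)-1\bigr),
\]
where $(x,e)$ runs over the non-Schur $B$-Brauer elements up to conjugacy.
\end{theorem}

To obtain a lower bound we use the derivations which arise from self-extensions of a simple module, as in \cite{BKL}. We show that the vanishing of a derivation in $\HH^1_{p'}(B)$ can be tested on matrices of finite order in characteristic zero. This test is preserved by Morita equivalences, and so can be carried out in a solvable group.

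\begin{theorem}\label{lower}
Suppose $B$ has a unique simple module $S$, and is not nilpotent. Then
\[
\dim \HH^1_{p'}(B)\geq \dim\Ext^1_B(S,S)>r(B).
\]
\end{theorem}

Theorems \ref{upper} and \ref{lower} together prove Theorem \ref{main}. More precisely, they show that a non-nilpotent block with $l(B)=1$ has a non-Schur Brauer element $(x,e)$ with $l(e)>1$. Theorem \ref{small}, which gives a second proof of Theorem \ref{main}, uses a construction of elements $xz$ in solvable groups (Lemma \ref{xz}). There the reduction is made through a lattice of generalised decomposition numbers.

\section{Preliminaries}

\subsection{Blocks}
Throughout, $B=kGb$ is a block with defect group $D$, and modules are finitely generated. We fix a complete discrete valuation ring $\OO$ with maximal ideal $\mathfrak p$, residue field $k$, and field of fractions $K$ of characteristic zero. None of the statements above is affected by enlarging $k$. We therefore take $\OO$ as large as is needed for the finitely many groups in each argument. We also write $b$ for its lift to $\OO G$, and we call two blocks \emph{Morita equivalent over $\OO$} when their lifts are Morita equivalent $\OO$-algebras. A \emph{trace function} on an algebra is a linear form which vanishes on commutators.

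For $h\in G$ we write $(kG)^h$ for the centralizer of $h$ in $kG$. For a $p$-element $x$, the Brauer homomorphism $\Br_x\colon (kG)^x\to kC_G(x)$ is surjective. A \emph{$B$-Brauer element} is a pair $(x,e)$, where $e$ is a block of $kC_G(x)$ with $\Br_x(b)e=e$. For each $y\in\langle x\rangle$ there is then a unique block $e'$ of $kC_G(y)$ with $\Br_x(e')e=e$, and we write $(y,e')\leq (x,e)$.

A primitive idempotent $j$ of $(kG)^x$ is \emph{local} if $\Br_x(j)\neq0$. In that case $\Br_x(j)$ is a primitive idempotent in some block $e$ of $kC_G(x)$, and we say that $j$ \emph{belongs to} $e$. Up to conjugacy in $(kG)^x$, exactly $l(e)$ local primitive idempotents belong to $e$. The other primitive idempotents are described by Puig's form of Green's indecomposability theorem.

\begin{proposition}[{\cite[Theorem 23.1]{The}}]\label{green}
If a primitive idempotent $j$ of $(kG)^x$ is not local, then $x\neq 1$ and $j=\sum_{m=0}^{p-1}x^mj'x^{-m}$, where $j'$ is an idempotent of $(kG)^{x^p}$ and the summands are orthogonal.
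\end{proposition}

Fix a source idempotent $i\in B^D$, and let $A=iBi$ be the source algebra. For each $x\in D$ the idempotent $\Br_x(i)$ lies in a single block $e_x$ of $kC_G(x)$, and $(y,e_y)\leq(x,e_x)$ for $y\in\langle x\rangle$. Every $B$-Brauer element is conjugate to some $(x,e_x)$. In the fusion system $\F$ determined by $i$, two elements $x,y$ are conjugate exactly when $(x,e_x)$ and $(y,e_y)$ are conjugate in $G$. The functor $M\mapsto iM$ is a Morita equivalence from $B$ to $A$, the algebra $A$ is free over $kD$, and some simple $A$-module has dimension prime to $p$. For these facts see \cite[\S\S38--44]{The}.

The focal subgroup $\foc(\F)$ is generated by the elements $x^{-1}y$ with $x$ and $y$ conjugate in $\F$. It equals $\hyp(\F)[D,D]$, where $\hyp(\F)$ is the hyperfocal subgroup, and $B$ is nilpotent if and only if $\hyp(\F)=1$; see \cite[Part I, \S7]{AKO}.

\begin{proposition}\label{hyperfocal}
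Let $Q=\hyp(\F)$.
\begin{enumerate}[(i)]
\item \cite[Theorem 1.8]{Pui00} The algebra $A$ has a grading by $D/Q$ in which $xi$ has degree $xQ$ for all $x\in D$.
\item \cite[Corollary 2.2]{KLN} The group $Q/[Q,D]$ is a direct factor of $D/[Q,D]$.
\end{enumerate}
\end{proposition}

The elementary divisors of the Cartan matrix of $B$ are powers of $p$, and the largest is $|D|$. In particular, if $l(B)=1$ then the Cartan matrix is $(|D|)$.

We call $B$ \emph{reduced} if $G$ is $p$-solvable, $O_{p'}(G)$ is central, and $D$ is a Sylow $p$-subgroup of $G$.

\begin{theorem}\label{imported}\leavevmode
\begin{enumerate}[(i)]
\item \cite{ZZ} If $l(B)=1$ and $\OO$ is sufficiently large, then $B$ is Morita equivalent over $\OO$ to a block of a finite solvable group.
\item \cite{Fon}, \cite[\S10.6]{Lin} Every block of a $p$-solvable group is Morita equivalent over $\OO$ to a reduced block.
\item \cite[Theorem 8.2]{Pui99} A block which is Morita equivalent over $\OO$ to a nilpotent block is nilpotent.
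\end{enumerate}
\end{theorem}

We need one more standard fact. For a finite group $C$, the $p$-th power map is well defined and additive on $kC/[kC,kC]$. A large $p$-power of an element of $C$ is a $p'$-element, so iteration gives the following.

\begin{lemma}\label{frobenius}
If $a\in kC$ satisfies $a\equiv a^p$ modulo $[kC,kC]$, then $a$ is congruent modulo $[kC,kC]$ to a linear combination of $p'$-elements.
\end{lemma}

\subsection{Derivations}
Let $\sigma\colon kG\to k$ be the trace function giving the coefficient of $1$. We regard a derivation of $B$ as a derivation of $kG$ which vanishes on $kG(1-b)$. Given a derivation $f$ of $kG$, an element $h\in G$, and $a\in(kG)^h$, put
\[
\tau_h(a)=\sigma\bigl(ah^{-1}f(h)\bigr).
\]

\begin{lemma}\label{tau}\leavevmode
\begin{enumerate}[(i)]
\item The map $\tau_h$ is a trace function on $(kG)^h$, and $\tau_{ghg^{-1}}(gag^{-1})=\tau_h(a)$ for $g\in G$.
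\item If $a$ commutes with a subgroup $L\leq G$, then $h\mapsto\tau_h(a)$ is a homomorphism $L\to k^+$.
\item If $a\in (kG)^{h^p}$, then $\tau_h\bigl(\sum_{m=0}^{p-1}h^mah^{-m}\bigr)=\tau_{h^p}(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying $f$ to $ah=ha$ gives $ah^{-1}f(h)-h^{-1}f(h)a=f(a)-h^{-1}f(a)h$. Multiply by $a'\in(kG)^h$ and apply $\sigma$ to get $\tau_h(a'a)=\tau_h(aa')$. Next,
\[
f(ghg^{-1})=gf(h)g^{-1}+[f(g)g^{-1},ghg^{-1}],
\]
and the commutator pairs to zero under $\sigma$ with anything that commutes with $ghg^{-1}$. This proves (i). Parts (ii) and (iii) follow from the identities
\[
(hh')^{-1}f(hh')=h'^{-1}\bigl(h^{-1}f(h)\bigr)h'+h'^{-1}f(h'),\qquad
h^{-p}f(h^p)=\sum_{m=0}^{p-1}h^{-m}\bigl(h^{-1}f(h)\bigr)h^m. \qedhere
\]
\end{proof}

For $y\in G$, define the homomorphism $f_y\colon C_G(y)\to k^+$ by $f_y(h)=\tau_h(y^{-1})$. The centralizer decomposition \cite[Theorem 2.11.2]{Ben} is the isomorphism
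\[
\HH^1(kG)\cong\bigoplus_y\Hom(C_G(y),k^+),\qquad f\mapsto (f_y)_y,
\]
where $y$ runs over representatives of the conjugacy classes.

We will need its inverse. Let $t_1,\dots,t_m$ represent the left cosets of $C_G(y)$ in $G$, and write $gt_s=t_{g(s)}h_s(g)$ with $h_s(g)\in C_G(y)$. Then $\varphi\colon C_G(y)\to k^+$ corresponds to the derivation
\begin{equation}\label{gamma}
\gamma_y(\varphi)\colon g\mapsto\sum_{s=1}^m\varphi(h_s(g))\,g\,t_syt_s^{-1}.
\end{equation}

\begin{definition}
A derivation $f$ is \emph{singular} if $f_z=0$ for every $p'$-element $z\in G$.
\end{definition}

Thus $\HH^1_{p'}(B)$ is the space of derivations of $B$ modulo the singular ones.

Finally, let $M$ be a $B$-module, with representation $\rho\colon kG\to\End_k(M)$, and let $\xi\in\Ext^1_B(M,M)$. The middle term of $\xi$ has the form $\widetilde M=M\otimes k[\varepsilon]$, where $\varepsilon^2=0$. An element $a\in kG$ acts on it as $\rho(a)+\varepsilon\partial(a)$, for a derivation $\partial\colon kG\to\End_k(M)$. Composing $\partial$ with the bimodule map $\End_k(M)\to kG$ dual to $\rho$ gives a derivation $f^\xi$ of $B$. It is characterised by
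\begin{equation}\label{fxi}
\sigma\bigl(a'f^\xi(a)\bigr)=\tr\bigl(\rho(a')\partial(a)\bigr)\qquad(a,a'\in kG).
\end{equation}
The assignment $\xi\mapsto f^\xi$ induces a linear map $\Ext^1_B(M,M)\to\HH^1(B)$.

\section{Non-Schur Brauer elements and nilpotency}

In this section we prove Theorem \ref{upper}, and the second inequality of Theorem \ref{lower}.

\subsection{The upper bound}
Say that an idempotent $j\in(kG)^x$ is \emph{adapted} to a Brauer element $(x,e)$ if $\Br_y(j)e'=\Br_y(j)$ whenever $(y,e')\leq(x,e)$. For example, $i$ is adapted to $(x,e_x)$ for every $x\in D$. If $j$ is adapted to $(x,e)$ and $(y,e')\leq(x,e)$, then every idempotent of $j(kG)^yj$ is adapted to $(y,e')$.

\begin{lemma}\label{schur}
Let $f$ be a derivation of $kG$, and let $(x,e)$ be a $B$-Brauer element which is not non-Schur. For each idempotent $j_0\in kC_G(x)e$ there is an idempotent $j\in(kG)^x$, adapted to $(x,e)$, with $\Br_x(j)=j_0$ and $\tau_x(j)=0$.
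\end{lemma}
\begin{proof}
Write $C=C_G(x)$. Since $\Br_x$ maps $(kG)^C$ onto $Z(kC)$, we may choose a primitive idempotent $\eta$ of $(kG)^C$ with $\Br_x(\eta)=e$. For $y\in\langle x\rangle$ the homomorphism $\Br_y\colon(kG)^C\to(kC_G(y))^C$ is also surjective. So $\Br_y(\eta)$ is primitive in $(kC_G(y))^C$, and lies in a single block $e'$ of $kC_G(y)$. Applying $\Br_x$ shows that $(y,e')\leq(x,e)$. Hence $\eta$ is adapted to $(x,e)$. So is $j=\eta j_0$, and $\Br_x(j)=j_0$.

Let $z\in C$ be a $p'$-element. By Lemma \ref{tau}(ii), the map $h\mapsto\tau_h(\eta z)$ is a homomorphism from $C_C(z)=C_G(xz)$ to $k^+$. It vanishes on $xz$ by hypothesis, and on $z$ because $z$ is a $p'$-element. So $\tau_x(\eta z)=0$. The trace function $a\mapsto\tau_x(\eta a)$ on $kC$ therefore vanishes on all $p'$-elements. By Lemma \ref{frobenius} it vanishes on $j_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
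Choose a $B$-module $M$ with $\dim iM$ prime to $p$, and let $\chi\colon kG\to k$ be its trace. Then $\chi(i)\neq0$. By Proposition \ref{green}, $\chi$ vanishes on the primitive idempotents of $(kG)^x$ which are not local.

Given a $B$-Brauer element $(x,e)$, let $j_1,\dots,j_{l(e)}$ represent the classes of local primitive idempotents belonging to $e$. The vector $(\chi(j_s))_s$ is non-zero. To see this, conjugate $(x,e)$ to a pair $(x,e_x)$ with $x\in D$, and decompose $i$ in $(kG)^x$. Hence the requirement
\begin{equation}\label{proportional}
(\tau_x(j_s))_s\in k\cdot(\chi(j_s))_s
\end{equation}
imposes at most $l(e)-1$ linear conditions on a derivation $f$. By Lemma \ref{tau}(i) it depends only on the conjugacy class of $(x,e)$.

Let $\mathcal D$ be the space of derivations of $B$ satisfying \eqref{proportional} at every non-Schur Brauer element. It suffices to show that the singular members of $\mathcal D$ have codimension at most $r(B)$ in $\mathcal D$.

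Take $f\in\mathcal D$. We claim that for each $B$-Brauer element $(x,e)$ there is a scalar $\theta(x,e)$ such that
\begin{equation}\label{theta}
\tau_x(j)=\theta(x,e)\chi(j)\quad\text{for all idempotents $j$ adapted to $(x,e)$.}
\end{equation}
By conjugation it is enough to treat $(x,e_x)$ with $x\in D$. Taking $j=i$ then shows that the scalar is unique if it exists, so it depends only on the conjugacy class of $(x,e)$.

We use induction on the order of $x$. If $x=1$ then $\tau_x=0$. Suppose $x\neq1$. By induction and Lemma \ref{tau}(ii),
\[
\theta(x^p,e_{x^p})\chi(i)=\tau_{x^p}(i)=p\,\tau_x(i)=0,
\]
so $\theta(x^p,e_{x^p})=0$. Let $j$ be an adapted primitive idempotent of $(kG)^x$ which is not local, and take $j'$ as in Proposition \ref{green}. Then $j'$ is adapted to $(x^p,e_{x^p})$, and Lemma \ref{tau}(iii) gives
\[
\tau_x(j)=\tau_{x^p}(j')=0=\chi(j).
\]
An adapted local primitive idempotent belongs to $e_x$, so it remains to check \eqref{proportional}. If $(x,e_x)$ is non-Schur, this holds by the definition of $\mathcal D$. Otherwise apply Lemma \ref{schur} with $j_0=\Br_x(j_s)$. The resulting idempotent is the sum of one conjugate of $j_s$ and some adapted primitive idempotents which are not local. Hence $\tau_x(j_s)=0$ for all $s$. This proves the claim.

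Define $\theta_f\colon D\to k^+$ by $\theta_f(x)=\theta(x,e_x)=\tau_x(i)/\chi(i)$. This is a homomorphism by Lemma \ref{tau}(ii), and it is constant on $\F$-classes. We obtain a linear map
\[
\mathcal D\to\Hom(D/\foc(\F),k^+),\qquad f\mapsto\theta_f,
\]
whose target has dimension $r(B)$. We finish by showing that its kernel consists of singular derivations.

Suppose $\theta_f=0$. Let $x$ be any $p$-element of $G$, and $j$ a primitive idempotent of $(kG)^x$. If $jb=0$ then $\tau_x(j)=0$, because $f(x)\in B$. If $j\in B$ is local, then it belongs to a $B$-Brauer element $(x,e)$. It is conjugate in $(kG)^x$ to a summand of the adapted idempotent $\eta$ from the first paragraph of the proof of Lemma \ref{schur}, so $\tau_x(j)=0$ by \eqref{theta}. If $j$ is not local, then $\tau_x(j)=0$ by Proposition \ref{green}, Lemma \ref{tau}(iii) and induction on the order of $x$. So $\tau_x$ vanishes on all idempotents.

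A $p'$-element $z$ and its inverse are linear combinations of idempotents of $k\langle z\rangle$. Therefore $f_z(x)=0$ for all $p$-elements $x\in C_G(z)$, and so $f_z=0$.
\end{proof}

\subsection{A criterion for nilpotency}
The next result is modelled on Tate's criterion for $p$-nilpotency \cite{Tat}.

\begin{proposition}\label{tate}
Suppose $B$ has a unique simple module $S$, and $\dim\Ext^1_B(S,S)\leq r(B)$. Then $B$ is nilpotent.
\end{proposition}
\begin{proof}
Put $Q=\hyp(\F)$ and $P=D/Q$, so that $\dim H^1(P,k)=r(B)$. The only simple $A$-module is $V=iS$, so $\dim V$ is prime to $p$. For a $kP$-module $W$, use Proposition \ref{hyperfocal}(i) to make $V\otimes W$ an $A$-module: an element $a\in A$ of degree $u\in P$ acts as $a\otimes u$. The functor $W\mapsto V\otimes W$ is exact. It therefore induces maps
\[
\beta^n_W\colon H^n(P,W)\to\Ext^n_A(V,V\otimes W)
\]
which are compatible with long exact sequences.

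Follow $\beta^n_k$ by restriction to $D$, and then by the map induced by the trace $\End_k(V)\to k$. The composite is $\dim V$ times the inflation map $H^n(P,k)\to H^n(D,k)$. Inflation is injective for $n=1$. By Proposition \ref{hyperfocal}(ii), every $D$-invariant homomorphism $Q\to k^+$ extends to $D$. The five-term exact sequence then shows that inflation is also injective for $n=2$. So $\beta^1_k$ and $\beta^2_k$ are injective, and the hypothesis makes $\beta^1_k$ bijective.

Every non-zero $W$ fits into an exact sequence $0\to k\to W\to W'\to0$. Apply the four lemma to $\beta^1_k,\beta^1_W,\beta^1_{W'},\beta^2_k$. By induction on $\dim W$, we find that $\beta^1_W$ is always surjective.

Taking $W=kP$ gives $\Ext^1_A(V,V\otimes kP)=0$. Hence $V\otimes kP$ is an injective $A$-module, and so a projective one. Its restriction to $Q$ is therefore projective. But this restriction is a sum of copies of $V$, whose dimension is prime to $p$. Thus $Q=1$.
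\end{proof}

\section{Reduction to blocks of $p$-solvable groups}

\subsection{Reduction for derivations}
We first describe the singular derivations without reference to the group basis. Write $\Tr$ for the sum of the diagonal entries of a matrix over a group algebra, and use bars for reduction modulo $\mathfrak p$. For a derivation $f$ of $kG$, applied to matrices entrywise, and for $u\in\GL_n(\OO G)$, set
\[
\langle f,u\rangle=\sigma\bigl(\Tr(\bar u^{-1}f(\bar u))\bigr).
\]
The use of the logarithm in the next proof comes from the study of torsion in $K_1$ of $p$-adic group rings; see \cite{Wal} and \cite{Oli}.

\begin{proposition}\label{torsion}
A derivation $f$ of $kG$ is singular if and only if $\langle f,u\rangle=0$ for all $n$ and all $u\in\GL_n(\OO G)$ of finite order.
\end{proposition}
\begin{proof}
Suppose first that these pairings vanish. Take a $p'$-element $z$, an element $h\in C_G(z)$, and an idempotent $j\in k\langle z\rangle$. Since $j$ lifts to $\OO\langle z\rangle$, there is a unit $u\in\OO G$ of finite order with $\bar u=hj+(1-j)$. We have $f(\bar u)=f(h)j+(h-1)f(j)$. Now
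\[
f(j)\in jkG(1-j)+(1-j)kGj,
\]
so $\sigma(af(j))=0$ whenever $a$ commutes with $j$. It follows that $0=\langle f,u\rangle=\tau_h(j)$. These idempotents span $k\langle z\rangle$, so $f_z(h)=0$.

Conversely, suppose $f$ is singular, and let $u\in\GL_n(\OO G)$ have finite order. Inner derivations pair to zero with $u$. By linearity we may therefore assume that $f=\gamma_y(\varphi)$, where $y$ is not a $p'$-element and $\varphi$ is a homomorphism from $C=C_G(y)$ to $\mathbb F_p$.

In the notation of \eqref{gamma}, let $\mu\colon\OO G\to M_m(\OO C)$ be the algebra homomorphism sending $g$ to the monomial matrix with entry $h_s(g)$ in position $(g(s),s)$. Let $\delta$ be the derivation $h\mapsto\varphi(h)h$ of $kC$. For $g,g'\in G$, the coefficient of $y^{-1}$ in $\Tr\bigl(\mu(g')\,\delta(\mu(g))\bigr)$ is
\[
\sum_{s\,:\,t_s^{-1}g'gt_s=y^{-1}}\varphi(h_s(g))=\sigma\bigl(g'f(g)\bigr).
\]
Put $v=\mu(u)\in\GL_{mn}(\OO C)$. By bilinearity, $\langle f,u\rangle$ is the coefficient of $y^{-1}$ in $\Tr(\bar v^{-1}\delta(\bar v))$.

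Let $\zeta\in\OO$ be a primitive $p$-th root of unity, and put $\pi=\zeta-1$. Let $\alpha$ be the automorphism $h\mapsto\zeta^{\varphi(h)}h$ of $\OO C$. Then
\[
v^{-1}\alpha(v)=1+\pi w,\qquad\text{where } w\in M_{mn}(\OO C)\text{ and }\bar w=\bar v^{-1}\delta(\bar v).
\]
The elements $\pi^{r-1}/r$ lie in $\OO$ and tend to zero. They lie in $\mathfrak p$ unless $r=1$ or $r=p$, and $\pi^{p-1}/p\equiv-1$ modulo $\mathfrak p$. So
\[
\Lambda=\pi^{-1}\log(1+\pi w)=\sum_{r\geq1}(-1)^{r-1}\frac{\pi^{r-1}}{r}w^r
\]
belongs to $M_{mn}(\OO C)$, and $\bar\Lambda=\bar w-\bar w^p$.

Let $\psi\in\Irr(C)$, and apply an $\OO$-representation affording $\psi$ to the entries of these matrices. Since $v$ and $\alpha(v)$ have finite order, the image of $1+\pi w$ has determinant a root of unity. The logarithm of this determinant is $\pi\psi(\Tr\Lambda)$, so $\psi(\Tr\Lambda)=0$. As this holds for all $\psi$, the coefficients of $\Tr\Lambda$ sum to zero over each conjugacy class of $C$. Reducing modulo $\mathfrak p$, we obtain
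\[
\Tr\bar w\equiv\Tr(\bar w^p)\equiv(\Tr\bar w)^p\pmod{[kC,kC]}.
\]
By Lemma \ref{frobenius}, $\Tr\bar w$ is a linear combination of commutators and $p'$-elements. The element $y^{-1}$ is central in $C$ and is not a $p'$-element, so its coefficient in $\Tr\bar w$ is zero.
\end{proof}

\begin{proposition}\label{invariance}
Suppose $B$ and $B'$ are Morita equivalent over $\OO$. Let $\xi$ be a self-extension of a $B$-module $M$, and $\xi'$ the corresponding self-extension for $B'$. Then $f^\xi$ is singular if and only if $f^{\xi'}$ is.
\end{proposition}
\begin{proof}
Let $X$ be a projective $\OO Gb$-module, and $g$ an automorphism of $X$ of finite order. Then $g$ acts on the free $k[\varepsilon]$-module $\Hom_{\OO G}(X,\widetilde M)$. Consider the condition that the determinant of this action lies in $k$ for all such pairs $(X,g)$. It is preserved by the Morita equivalence. We show that it holds exactly when $f^\xi$ is singular.

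Add to $X$ a projective $\OO G$-module on which $g$ acts trivially, so that $X$ becomes free. The condition then says that every $u\in\GL_n(\OO G)$ of finite order acts on $\widetilde M^n$ with determinant in $k$. By \eqref{fxi}, this determinant is
\[
\det\bigl(\rho(\bar u)+\varepsilon\partial(\bar u)\bigr)=\det\rho(\bar u)\cdot\bigl(1+\varepsilon\langle f^\xi,u\rangle\bigr).
\]
Now apply Proposition \ref{torsion}.
\end{proof}

\subsection{Reduction for Brauer elements of small order}
Let $q$ be as in Theorem \ref{small}, and let $R\subset\OO$ be the ring generated by a primitive $q$-th root of unity. Only one prime of $R$ lies over $p$, so $R[1/p]\cap\OO=R$.

We recall some facts from \cite[Chapter 5]{Nav}. Let $x$ run over representatives of the classes of $p$-elements. For each $B$-Brauer element $(x,e)$ and each $\phi\in\IBr(e)$ there is a column $d^x_\phi=(d^x_{\psi\phi})_{\psi\in\Irr(B)}$ of generalised decomposition numbers, and
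\begin{equation}\label{gendec}
\psi(xz)=\sum_e\sum_{\phi\in\IBr(e)} d^x_{\psi\phi}\,\phi(z)\qquad\text{for $p'$-elements } z\in C_G(x).
\end{equation}
Explicitly $d^x_{\psi\phi}=\psi(xj_\phi)$, where $j_\phi\in\OO C_G(x)$ is a primitive idempotent corresponding to $\phi$. These columns form a basis of $K^{\Irr(B)}$. For the standard Hermitian form $(\ ,\ )$ on vectors of cyclotomic numbers, columns attached to different Brauer elements are orthogonal. The Gram matrix of those attached to $(x,e)$ is the Cartan matrix of $e$.

For $x^q=1$, let $\LL(x,e)\subseteq R^{\Irr(B)}$ be the $R$-span of the columns attached to $(x,e)$. Let $\LL(B)$ be the orthogonal sum of these lattices. The vanishing argument in the next lemma is familiar from the theory of torsion units in group rings; compare \cite{Her}.

\begin{lemma}\label{lattice}
A Morita equivalence over $\OO$ between $B$ and $B'$ identifies $\LL(B)$ with $\LL(B')$.
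\end{lemma}
\begin{proof}
Let $X$ be a projective $\OO Gb$-module with an automorphism $g$ such that $g^q=1$. For $\psi\in\Irr(B)$, afforded by a $KG$-module $M_\psi$, let $t_\psi\in R$ be the trace of $g$ on $\Hom_{\OO G}(X,M_\psi)$. It suffices to show that $\LL(B)$ is the $R$-span of the vectors $t=(t_\psi)_\psi$ obtained in this way.

Right multiplication by $x$ on $\OO Gbj_\phi$ gives the vector $d^x_\phi$. So it remains to show that every such $t$ lies in $\LL(B)$.

Write $X$ as a summand of a free module, and extend $g$ by zero to a matrix over $\OO G$. If $a$ is the trace of this matrix, then $t_\psi=\psi(a)$ for all $\psi$. By \eqref{gendec}, the coordinates of $t$ in the basis of columns therefore lie in $\OO$.

Suppose $x^q\neq1$, and let $h=xz$ for a $p'$-element $z\in C_G(x)$. Consider the cyclic subgroup of $G\times\langle g\rangle$ generated by $(h^{-1},g)$. Its subgroup of order $p$ lies in $G$, and $X$ is free over that subgroup. So $X$ is projective over the whole cyclic group, and its character vanishes at the $p$-singular element $(h^{-1},g)$. That is,
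\[
\sum_\psi t_\psi\,\psi(h^{-1})=0.
\]
By \eqref{gendec} and the linear independence of Brauer characters, $t$ is orthogonal to every $d^x_\phi$. So its coordinates at these columns vanish.

If $x^q=1$, then $(t,d^x_\phi)\in R$. Cartan determinants are powers of $p$, so the remaining coordinates of $t$ lie in $R[1/p]\cap\OO=R$.
\end{proof}

The next proof combines the uniqueness of orthogonal decompositions of definite lattices \cite{Kne} with an argument of Sambale \cite{Sam11}, who observed that Cartan matrices of rank at least two of blocks of $p$-solvable groups cannot be diagonalised as integral quadratic forms. We need both over $R$, so we give the details.

\begin{proposition}\label{transfer}
Suppose $B$ is Morita equivalent over $\OO$ to a block $B'$ of a $p$-solvable group. If $l(e)=1$ for all $B$-Brauer elements $(x,e)$ with $x^q=1$, then the same holds for $B'$.
\end{proposition}
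\begin{proof}
By hypothesis and Lemma \ref{lattice}, the lattice $\LL(B')$ has an orthogonal basis $v_1,\dots,v_n$ for which each $c_s=(v_s,v_s)$ is a power of $p$.

Suppose $v_a=w+w'$, where $w,w'\in\LL(B')$ are orthogonal, and write $w=\sum r_sv_s$. Since $(w,w)=(w,v_a)$, in every complex embedding of $R$ we have
\[
\sum_s|r_s|^2c_s=r_ac_a.
\]
Thus all conjugates of the algebraic integer $r_a$ lie in $[0,1]$. So $r_a$ is $0$ or $1$, and then $w=0$ or $w=v_a$. Consequently each $v_a$ lies in a single summand $\LL(x',e')$ of $\LL(B')$. Each summand therefore has a basis consisting of some of the $v_a$.

Fix such a summand. Let $e'$ have Cartan matrix $(c_{\phi\phi'})$ and defect groups of order $p^d$. Comparing elementary divisors over $\OO$, we find a basis vector $v_a\in\LL(x',e')$ with $c_a=p^d$.

The block $e'$ belongs to a $p$-solvable group $H$. By Fong's dimension formula \cite[Corollary 10.14]{Nav}, the projective cover of $\phi\in\IBr(e')$ has dimension $|H|_p\,\phi(1)_{p'}$. Hence
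\[
c_{\phi\phi}\leq|H|_p/\phi(1)_p\leq p^d.
\]
Suppose $d^{x'}_\phi=\sum r_sv_s$ with $r_a\neq0$. Choose an embedding in which $|r_a|\geq1$. Then $\sum|r_s|^2c_s=c_{\phi\phi}\leq c_a$ forces $r_s=0$ for $s\neq a$.

So exactly one column $d^{x'}_\phi$ involves $v_a$, and it is a multiple of $v_a$. It is orthogonal to all the other columns. The Cartan matrix of a block is indecomposable, so $l(e')=1$.
\end{proof}

\section{Reduced blocks with one simple module}

In the next three results $B$ is a reduced block with a unique simple module $S$, affording the representation $\rho$. Put $N=O_p(G)$ and $Z=O_{p'}(G)$. The Hall--Higman lemma gives $C_G(N)\leq NZ$. In particular $N\neq1$ if $D\neq1$.

\subsection{Construction of the elements $xz$}

\begin{lemma}\label{xz}
The dimension of $S$ is prime to $p$. Moreover, let $U$ be a normal $p$-subgroup of $G$, and let $c\colon U\to\End_k(S)$ be a non-zero homomorphism to the additive group which commutes with conjugation by $G$. Then there are a $p'$-element $z\in G$ and an element $x\in C_U(z)$ with
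\[
\tr\bigl(\rho(z)^{-1}c(x)\bigr)\neq0.
\]
\end{lemma}
\begin{proof}
Let $H$ be a Hall $p'$-subgroup of $G$, and $T$ a simple $kH$-submodule of $S$. The module induced from $T$ is projective of dimension $|D|\dim T$, and maps onto $S$. The projective cover of $S$ has dimension $|D|\dim S$, so $T=S$. Hence $\dim S$ is prime to $p$, and $\rho(H)$ spans $\End_k(S)$.

We may therefore choose $z\in H$ so that the homomorphism $x\mapsto\tr(\rho(z)^{-1}c(x))$ is non-zero on $U$. This homomorphism is invariant under conjugation by $z$, so it vanishes on $[U,z]$. Coprime action gives $U=C_U(z)[U,z]$, so it is non-zero on $C_U(z)$.
\end{proof}

\begin{lemma}\label{inflated}
If $\xi\in\Ext^1_B(S,S)$ and $f^\xi$ is singular, then $\xi$ is inflated from a self-extension $\bar\xi$ of $S$ over $G/N$, and $f^{\bar\xi}$ is singular.
\end{lemma}
\begin{proof}
The group $N$ acts trivially on $S$, so $x\in N$ acts on $\widetilde S$ as $1+\varepsilon\partial(x)$. Thus $\partial|_N$ is a homomorphism which commutes with conjugation by $G$. By \eqref{fxi}, for a $p'$-element $z$ and $h\in C_G(z)$ we have
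\begin{equation}\label{component}
0=f^\xi_z(h)=\tr\bigl(\rho(z^{-1}h^{-1})\partial(h)\bigr).
\end{equation}
Lemma \ref{xz} now forces $\partial|_N=0$, so $N$ acts trivially on $\widetilde S$.

Each $p'$-element of $G/N$ is the image of a $p'$-element $z\in G$, and its centralizer is the image of $C_G(z)$. So \eqref{component} also shows that $f^{\bar\xi}$ is singular.
\end{proof}

\subsection{Brauer elements of small order}

\begin{proposition}\label{solvablesmall}
If $B$ is not nilpotent, then there is a $B$-Brauer element $(x,e)$ with $x^q=1$ and $l(e)>1$.
\end{proposition}
\begin{proof}
We first identify the Brauer elements $(x,e)$ with $x\in N$. The subgroup $C_N(x)$ is normal in $C_G(x)$, so the block idempotents of $kC_G(x)$ are supported on $p'$-elements which centralize $C_N(x)$. By Thompson's $A\times B$ lemma \cite[Theorem 5.3.4]{Gor}, these elements centralize $N$, and so lie in $Z$. The blocks of $kC_G(x)$ are therefore the primitive idempotents of $kZ$. The case $x=1$ shows that $b$ is one of them. So $(x,b)$ is a $B$-Brauer element for each $x\in N$.

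Since $B$ is not nilpotent, $G\neq D\times Z$. So some $p'$-element lies outside $Z$, and it acts non-trivially on $N$. By a theorem of Thompson (see \cite[Theorem 2.1]{BGH}), it acts non-trivially on a characteristic subgroup of $N$ of exponent dividing $q$. Hence $G$ has a non-central chief factor $U/U_0$, where $U\leq N$ has exponent dividing $q$.

Let $W$ be a simple quotient of the $kG$-module $k\otimes_{\mathbb F_p}U/U_0$. Then $W$ is not the trivial module, and $Z$ acts trivially on it. So $W\otimes S$ is a $B$-module, and it maps onto $S$. This gives a non-zero $kG$-homomorphism $W\to\End_k(S)$. Its image consists of endomorphisms of trace zero, since $W$ is simple and non-trivial.

Let $c\colon U\to W\to\End_k(S)$ be the composite, which is non-zero, and take $x$ and $z$ as in Lemma \ref{xz}. Then $x^q=1$. As $c(x)$ commutes with $\rho(C_G(x))$, the map
\[
\lambda(a)=\tr\bigl(\rho(a)c(x)\bigr)
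\]
is a trace function on $kC_G(x)b$. It satisfies $\lambda(b)=0$ and $\lambda(z^{-1}b)\neq0$.

Suppose $kC_G(x)b$ has only one simple module. Then all its primitive idempotents are conjugate. If $b$ is an orthogonal sum of $m$ of them, then $m$ divides $\dim S$, and so $m$ is prime to $p$. Hence $\lambda(b)=0$ implies that $\lambda$ vanishes on all idempotents. But $z^{-1}b$ is a linear combination of idempotents, a contradiction.
\end{proof}

\subsection{Proofs of the main theorems}
We now return to an arbitrary block $B$.

\begin{proof}[Proof of Theorem \ref{lower}]
The strict inequality is Proposition \ref{tate}. For the other inequality we prove the following statement by induction on $|D|$: if a block $B$ has a unique simple module $S$, and $\xi\in\Ext^1_B(S,S)$ has $f^\xi$ singular, then $\xi=0$.

If $D=1$ then $B$ is semisimple, and there is nothing to prove. Suppose $D\neq1$. By Theorem \ref{imported}(i) and (ii), $B$ is Morita equivalent over $\OO$ to a reduced block. The equivalence preserves the Cartan matrix $(|D|)$. By Proposition \ref{invariance} we may therefore assume that $B$ is reduced.

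Then $N=O_p(G)$ is non-trivial. By Lemma \ref{inflated}, $\xi$ is inflated from a self-extension $\bar\xi$ over $G/N$ with $f^{\bar\xi}$ singular. Modules in the block of $G/N$ containing $S$ inflate to $B$-modules, so $S$ is the only simple module of that block. Its defect groups have order at most $|D|/|N|$. By induction $\bar\xi=0$, and so $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Brauer element $(1,b)$ gives $l(B)=1$. Theorem \ref{upper} gives $\dim\HH^1_{p'}(B)\leq r(B)$. By Theorem \ref{lower}, $B$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Again $l(B)=1$, so $B$ is Morita equivalent over $\OO$ to a reduced block $B'$ by Theorem \ref{imported}(i) and (ii). By Proposition \ref{transfer} the hypothesis passes to $B'$. Proposition \ref{solvablesmall} shows that $B'$ is nilpotent, and Theorem \ref{imported}(iii) shows that $B$ is.
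\end{proof}

\begin{example}\label{ex}
Let $p=2$ and $G=(Q_8\times Q_8)\rtimes H$, where $H$ is extraspecial of order $27$. Let $H$ act through $H/Z(H)\cong C_3\times C_3$, with one factor acting faithfully on each copy of $Q_8$. Let $B$ be the block lying over a non-trivial character of $Z(H)$. Only one irreducible character of $H$ lies over this character, so $l(B)=1$. All involutions of $G$ are central, so $l(e)=1$ for every $B$-Brauer element $(x,e)$ with $x^2=1$. However $B$ has inertial quotient $C_3\times C_3$, and so is not nilpotent.
\end{example}

\end{document}
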